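\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{claim}[theorem]{Claim}
\newcommand\OO{\mathcal O}
\newcommand\HH{\mathcal H}
\newcommand\EE{\mathcal E}
\newcommand\KK{\mathcal K}
\newcommand\PP{\mathbb P}
\newcommand\QQ{\mathbb Q}
\newcommand\CC{\mathbb C}
\newcommand\VV{\mathbb V}
\newcommand\Gm{\mathbb G_m}
\DeclareMathOperator\ord{ord}
\DeclareMathOperator\coker{coker}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\PGL{PGL}

\begin{document}
\title{On Ueno's conjecture K for rigid analytic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Albanese map of a smooth proper $p$-adic rigid analytic variety of Kodaira dimension $0$ is a fiber space whose very general fiber has Kodaira dimension $0$. For varieties of non-negative Kodaira dimension, we prove Iitaka's inequality over every base that is projective or of maximal Albanese dimension. No analogue of the K\"ahler condition is assumed.
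\end{abstract}
\maketitle

\section{Introduction}

Suppose that $X$ is a complex projective manifold with $\kappa(X)=0$. Write $a:X\to A$ for the Albanese map and $F$ for a very general fiber. Ueno \cite{Ueno75} predicted the following.

\begin{conjecture}[Conjecture K]
1) The map $a$ is surjective and has connected fibers.

2) The Kodaira dimension of $F$ is $0$.

3) After a finite \'etale base change, $a$ is birational to the projection from a product.
\end{conjecture}

The first two parts are cases of Iitaka's conjecture $C_{n,m}$, the inequality
\begin{equation}\label{iitaka}
\kappa(X)\geq\kappa(F)+\kappa(Y)
\end{equation}
for a fiber space $X\to Y$ with very general fiber $F$. Part 1) is due to Kawamata \cite{Kaw81}. Chen and Hacon obtained the bound $\kappa(F)\leq\dim A$ in \cite{CH09} and part 2) in \cite{CH11}. The inequality \eqref{iitaka} was proved over abelian varieties in \cite{CP}, over bases of maximal Albanese dimension in \cite{HPS}, and for K\"ahler fiber spaces over tori in \cite{Wang}. Recent preprints of OpenAI prove $C_{n,m}$ for projective and K\"ahler manifolds \cite{OAI1,OAI2}; see also Fu and Xiao \cite{FX}. They also prove the existence of good minimal models \cite{OAI3}, which gives part 3) by \cite{Kaw85}.

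These results depend on a polarization, and they are false for arbitrary compact complex manifolds (cf.\ \cite[\S15]{Ueno75}). For instance, pull back the twistor family of a $2$-dimensional torus by the double cover of $\PP^1$ of genus $3$. The result is a threefold with trivial canonical bundle that maps onto a curve of genus $3$. Both 1) and \eqref{iitaka} fail for it.

Ueno also began the classification of proper rigid analytic varieties \cite{Ueno87}. This category contains non-algebraic tori, Hopf surfaces and Kodaira surfaces, and Hodge symmetry fails in it. Over a $p$-adic field, however, the Hodge to de Rham spectral sequence always degenerates, by Scholze \cite{Scholze}. Hansen and Li \cite{HL} constructed an Albanese map, whose target is an \emph{abeloid variety}, that is, a smooth proper connected rigid group.

We call a smooth proper connected rigid analytic variety over a $p$-adic field a \emph{rigid manifold}. Our main result is that 1) and 2) hold for all of them.

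\begin{theorem}\label{main}
Let $X$ be a rigid manifold with $\kappa(X)=0$. Then its Albanese map $a:X\to A$ is surjective with connected fibers, and a very general fiber $F$ has $\kappa(F)=0$. In particular $\dim A\leq\dim X$, with equality only if $X$ is bimeromorphic to $A$.
\end{theorem}

\begin{theorem}\label{sub}
Let $f:X\to Y$ be a fiber space of rigid manifolds. Then \eqref{iitaka} holds in each of the following cases:

a) $Y$ is of general type;

b) $Y$ is projective, and either $\kappa(X)\geq0$ or $H^0(X,\Omega^1_X)=0$;

c) $Y$ has maximal Albanese dimension and $\kappa(X)\geq0$.
\end{theorem}

Two examples show the limits of these statements. In Example \ref{ex1}, $Y$ is an elliptic curve, $\kappa(F)=0$ and $\kappa(X)=-\infty$. Thus the assumption on $X$ in b) and c) cannot be dropped. There $K_X$ is numerically trivial, so abundance fails too and cannot be used to prove the theorems. In Example \ref{ex2}, $K_X$ is trivial and the general Albanese fibers are not all bimeromorphic. Thus part 3) is false for rigid manifolds.

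Here is an outline of the proofs. The cohomology of a family of rigid manifolds has no polarization. Nevertheless, a dimension count based on degeneration shows that over a projective curve its Higgs bundle is semistable. Over a projective base this Higgs bundle is algebraic, even though the family is not. We may therefore move it to $\CC$, where the theorems of Simpson and Mochizuki turn its stable factors into polarized complex variations of Hodge structure. This gives a canonical bundle formula.

These variations come without a lattice, so the positivity theorem for integral variations in \cite{OAI1,FX} does not apply. We follow the strategy of those papers and replace the lattice by a theorem of Cadorel, Deng and Yamanoi \cite{CDY}. This proves a) and b).

Theorem \ref{main} then reduces to abeloid varieties that contain no curves and no divisors. For these we produce meromorphic functions on $X$ from the projective invariants of a discriminant. A local argument shows that they are ratios of pluricanonical forms.

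We do not know whether $\kappa(X)\geq0$ implies \eqref{iitaka} over an arbitrary non-algebraic base.

\subsection{Notation and conventions}\label{NC}
The ground field $k$ is a complete discretely valued extension of $\QQ_p$ with perfect residue field. We freely replace $k$ by finite extensions, so points and components are geometric. A \emph{fiber space} is a surjective morphism of manifolds with connected fibers. \emph{Very general} means outside a countable union of nowhere dense Zariski closed subsets. Such points exist by Baire's theorem. We write snc for simple normal crossings. The Kodaira dimension is the largest dimension of a pluricanonical image. A manifold has \emph{maximal Albanese dimension} if its Albanese map is generically finite onto its image.

We use Kiehl's coherence theorem, rigid GAGA, generic smoothness \cite[\S2]{BH} and functorial resolution of singularities \cite{Temkin}. Given these, the elementary theory of \cite[\S\S5--6]{Ueno75} holds with the same proofs. In particular:
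\begin{itemize}
\item $\kappa$ is invariant under modifications and finite \'etale covers, and does not decrease under generically finite covers;
\item pluricanonical forms restrict to general fibers, and plurigenera are upper semicontinuous;
\item Iitaka fibrations exist, also relatively over a projective base, and their very general fibers have $\kappa=0$;
\item $\kappa(X)\leq\kappa(F)+\dim Y$ for every fiber space (easy addition).
\end{itemize}

Let $X\to Z$ be a fiber space and $E\subset X$ a prime divisor that does not dominate $Z$. Then $E$ dominates a divisor on some modification of $Z$. Indeed, if the image of $E$ has codimension at least $2$, blowing it up lowers the order of vanishing along $E$ of the pull-back of a generator of $\omega_Z$.

\subsection{The Hodge to de Rham spectral sequence}
The following is our only input from $p$-adic Hodge theory.

\begin{theorem}\label{deg}
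Let $D$ be a reduced snc divisor on a smooth rigid variety $X$.

1) \cite{Scholze,DLLZ} If $X$ is proper, then the Hodge spectral sequence of $\Omega^\bullet_X(\log D)$ degenerates at $E_1$.

2) \cite{Guo} If $D$ is proper, then the maps
$$\mathbb H^i\big(D,\Omega^\bullet_X/\Omega^\bullet_X(\log D)(-D)\big)\to H^i(D,\OO_D)$$
are surjective.
\end{theorem}

To obtain 2), recall that by \cite[\S8]{Guo} the \'eh Hodge to de Rham spectral sequence of any proper rigid space over $k$ degenerates. On smooth spaces the \'eh differentials have the usual cohomology. By Mayer--Vietoris, the filtered \'eh de Rham cohomology of $D$ is therefore computed by the de Rham complexes of the strata of $D$. These resolve the quotient complex in 2).

\section{Semistable families}

Let $g:X\to S$ be a proper morphism of relative dimension $d$ from a smooth rigid variety, possibly disconnected, onto a smooth curve. We call $g$ \emph{semistable} if it is smooth outside a finite set $\Sigma$ and $D=g^*\Sigma$ is a reduced snc divisor. The semistable reduction theorem of \cite{KKMS} holds in our setting, since its proof needs only embedded resolution and toroidal blow-ups. Put
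$$\KK^\bullet=\Omega^\bullet_{X/S}(\log D),\qquad \HH^n=R^ng_*\KK^\bullet,\qquad \EE^{i,j}=R^jg_*\KK^i.$$
Thus $\KK^d=\omega_{X/S}$. The exact sequence
\begin{equation}\label{koszul}
0\to g^*\omega_S(\Sigma)\otimes\KK^{\bullet-1}\to\Omega^\bullet_X(\log D)\to\KK^\bullet\to0
\end{equation}
defines the logarithmic Gauss--Manin connection $\nabla$ on $\HH^n$ and the Higgs field $\theta:\EE^{i,j}\to\EE^{i-1,j+1}\otimes\omega_S(\Sigma)$.

The next two lemmas are versions of results of Steenbrink \cite{Steenbrink}. In them $S$ is a disc with coordinate $t$, and $\Sigma=\{0\}$.

\begin{lemma}\label{free}
The sheaf $\HH^n$ is locally free with fiber $\mathbb H^n(\KK^\bullet|_D)$ at $0$, and the residue of $\nabla$ is nilpotent.
\end{lemma}

\begin{proof}
For $c\neq0$, the connection $d-c\,dt/t$ has residue $-c$ along each component of $D$. By the homotopy argument of \cite[2.9--2.10]{EV}, the complex $\Omega^\bullet_X(\log D)|_D$ with this differential is acyclic. By \eqref{koszul}, this says that $\mathrm{Res}-c$ is invertible on $\mathbb H^n(\KK^\bullet|_D)$. Hence $\mathrm{Res}$ is nilpotent.

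Put $\partial=\nabla_{t\,d/dt}$, so that $\partial t=t(\partial+1)$. The exact sequence
$$0\to\HH^n/t\HH^n\to\mathbb H^n(\KK^\bullet|_D)\to\ker(t|\HH^{n+1})\to0$$
shows that $\partial$ is nilpotent on the first term and $\partial+1$ is nilpotent on the last. Let $T$ be the torsion of $\HH^{n+1}$ at $0$. As $T/tT$ embeds in $\HH^{n+1}/t\HH^{n+1}$, the eigenvalues of $\partial$ on $T$ are non-negative integers. So $\ker t=0$. Away from $0$, local freeness follows from the existence of a connection.
\end{proof}

\begin{lemma}\label{sat}
If a section $\sigma$ of $g_*\omega_{X/S}$ does not vanish identically on $D$, then its class in $\HH^d$ does not vanish at $0$.
\end{lemma}

\begin{proof}
By Serre duality \cite{vdP} there is a class $c\in H^d(\OO_D)$ with $\sigma c\neq0$ in $H^d(\omega_D)$. Since $D$ is the divisor of $t$, the map $\Omega^\bullet_X\to\KK^\bullet|_D$ kills $\Omega^\bullet_X(\log D)(-D)$. By part 2) of Theorem \ref{deg}, $c$ lifts to a class $\tilde c\in\mathbb H^d(\KK^\bullet|_D)$. The product $[\sigma]\tilde c$ is the image of $\sigma c$ under the surjection
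$$H^d(\omega_D)\to\mathbb H^{2d}(\KK^\bullet|_D).$$
The dimension of the source is the number of connected components of $D$. By Lemma \ref{free}, that of the target is the number of components of a smooth fiber, which is at least as large. So the map is bijective and $[\sigma]\neq0$.
\end{proof}

\begin{proposition}\label{ss}
Let $g$ be semistable over a projective curve $S$. Then the $\EE^{i,j}$ are locally free, and they are the graded pieces of the Hodge filtration of $\HH^{i+j}$. For each $n$, the bundle $\EE=\bigoplus_{i+j=n}\EE^{i,j}$ has degree $0$ and has no $\theta$-invariant subsheaf of positive degree.
\end{proposition}

\begin{proof}
Add two new points $x_1,x_2$ to $\Sigma$, and take a double cover of $S$ branched exactly at these points. Let $N$ be the anti-invariant part of its structure sheaf. This line bundle has a logarithmic connection with residue $1/2$ at $x_1$. The pull-back of $X$ to the double cover is smooth. So, by Theorem \ref{deg}, the Hodge and de Rham cohomologies of $\Omega^\bullet_X(\log D)\otimes g^*N$ have the same total dimension.

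We estimate both. Let $M$ be $\bigoplus\EE^{i,j}$ in the first case and $\bigoplus\HH^n$ in the second. These have the same rank $b$, by degeneration on a general fiber. In each case the total dimension is $\dim\ker\varphi+\dim\coker\varphi$, where $\varphi$ is the connecting map of \eqref{koszul} twisted by $N$. The Leray filtration has two steps, and on its graded pieces $\varphi$ induces the maps
$$\varphi_i:H^i(S,M\otimes N)\to H^i(S,M\otimes N\otimes\omega_S(\Sigma)),\qquad i=0,1,$$
given by $\theta$ or $\nabla$. Put $\delta=\deg\omega_S(\Sigma)$. The snake lemma and Riemann--Roch give
\begin{align*}
\dim\ker\varphi+\dim\coker\varphi&\geq\dim\ker\varphi_1+\dim\coker\varphi_0\\
&=b\delta+\dim\ker\varphi_0+\dim\coker\varphi_1,
\end{align*}
with equality when $\ker\varphi_0$ and $\coker\varphi_1$ vanish.

In the de Rham case they do vanish. Indeed, $\ker\varphi_0$ and the dual of $\coker\varphi_1$ are spaces of flat sections of connections whose residue at $x_1$ is a scalar in $\frac12+\mathbb Z$. So the common dimension is $b\delta$, and $\ker\varphi_0=0$ in the Hodge case too. That is,
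\begin{equation}\label{van}
H^0(S,\ker\theta\otimes N)=0.
\end{equation}

Since $\theta$ is nilpotent, \eqref{van} shows that the $\EE^{i,j}$ are torsion free. The relative Hodge spectral sequence degenerates generically, hence everywhere. Moreover $\deg\EE=\deg\HH^n=0$ by Lemma \ref{free}.

By \eqref{van}, the degree of a line subsheaf of $\ker\theta$ is bounded in terms of $(S,\Sigma)$ alone. Suppose that $\EE'\subset\EE$ is invariant, of rank $r$ and positive degree. For every $l>0$, the line bundle $(\det\EE')^l\subset\EE^{\otimes rl}$ is invariant, hence killed by $\theta$. The $rl$-fold fiber product of $X$ has a semistable model over $(S,\Sigma)$, obtained by blowing up components of fibers (cf.\ \cite{Hartl}). A meromorphic connection has at most one lattice with logarithmic poles and nilpotent residues. So the K\"unneth formula over $S\setminus\Sigma$ shows that $\EE^{\otimes rl}$ is a direct summand of the Higgs bundle of this model. For $l\gg0$ this contradicts the bound.
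\end{proof}

We next relate orders of pluricanonical forms to orders of cohomology classes. Let $g:X\to Z$ be a fiber space of relative dimension $d$. Let $s\neq0$ be a meromorphic section of $\omega_{X/Z}^m$ none of whose poles dominates $Z$. The \emph{root cover} of $s$ is the functorial resolution $X'$ of the normalized $\mu_m$-cover on which $s=\sigma^m$. It may be disconnected, and $\sigma$ is a holomorphic $d$-form on the general fiber of $X'\to Z$.

Let $P\subset Z$ be a prime divisor such that $g^*P$ has snc support. For a component $E$ of $g^*P$ that dominates $P$, let $e_E$ be its multiplicity. Let $m\,o_E$ be the order along $E$ of $s$, viewed as a section of $(\omega_X(E)\otimes g^*\omega_Z(P)^{-1})^m$. Put
$$t_P=\min_E\,o_E/e_E.$$
If $\eta$ is a meromorphic $lm$-canonical form on $Z$, then the pluricanonical form $s^l\eta$ on $X$ satisfies
\begin{equation}\label{order}
1+\frac{\ord_E(s^l\eta)}{lm}=o_E+e_E\Big(1+\frac{\ord_P\eta}{lm}\Big).
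\end{equation}

\begin{lemma}\label{ordlem}
Let $\gamma:S\to Z$ be a map from a small disc, with $z=\gamma(0)$ a general point of $P$ and $\gamma(S)\not\subset P$. Let $X_S\to S$ be a semistable modification of the pull-back of $X'$. Then the class of $\sigma$ in $\HH^d$ has order $t_P\ord_0\gamma^*P$ at $0$.
\end{lemma}

\begin{proof}
Let $u$ be an equation of $P$, and let $l$ be sufficiently divisible. Near $g^{-1}(z)$, the relative logarithmic pluricanonical form $s^lu^{-lmt_P}$ is holomorphic. It is generically non-zero on $E\cap g^{-1}(z)$ if $E$ computes $t_P$. Its pull-back to $X_S$ is a holomorphic section of $\omega_{X_S/S}^{lm}$.

Since $g$ is flat over $z$, some component of the central fiber of $X_S$ maps generically finitely onto a component of $E\cap g^{-1}(z)$. The pull-back is non-zero on it. So the least order of $\sigma$ along a component of the central fiber is $t_P\ord_0\gamma^*u$. Now apply Lemma \ref{sat}.
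\end{proof}

For projective manifolds, the next lemma is a case of a theorem of Viehweg and Zuo \cite{VZ}.

\begin{lemma}\label{three}
A rigid manifold $X$ with $p_g(X)>0$ has no surjective morphism to $\PP^1$ that is smooth over $\Gm$.
\end{lemma}

\begin{proof}
After a base change $z\mapsto z^e$, we may assume that such a morphism is semistable with $\Sigma=\{0,\infty\}$. Then $\omega_{\PP^1}(\Sigma)$ is trivial, so $\theta$ preserves the Harder--Narasimhan filtration of $\EE$. By Proposition \ref{ss}, $\EE$ is a trivial vector bundle. But $p_g(X)>0$ gives an inclusion $\OO(2)\subset\EE^{d,0}$.
\end{proof}

\begin{proposition}\label{fun}
Let $f:X\to Y$ be a fiber space with $\kappa(X)\geq0$ and $\kappa(F)>0$. Then some meromorphic function on $X$ is non-constant on the general fiber of $f$.
\end{proposition}

\begin{proof}
Choose $m$ such that $f_*\omega_X^m$ has rank $N+1\geq2$. After modifying $Y$ and $X$, the relative pluricanonical map is a morphism $X\to\PP(\mathcal G)$, with $\mathcal G$ a vector bundle on $Y$. Let $Z$ be its image. The general fiber $Z_y$ is irreducible and spans $\PP(\mathcal G_y)=\PP^N$. Let $X'$ be a component of the root cover of a pluricanonical form on $X$, so that $p_g(X')>0$. Choose a closed subspace $\Delta\subsetneq Z$ outside which $Z$ and the map $X'\to Z$ are smooth.

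\begin{claim}
For general $y$, only finitely many projective transformations preserve both $Z_y$ and $\Delta_y$.
\end{claim}

Otherwise $\mathbb G_a$ or $\Gm$ acts non-trivially on $Z_y\setminus\Delta_y$. By Rosenlicht's theorem, a dense invariant open subset has a geometric quotient $Q$. Compactify $Q$ and resolve $X'_y\dashrightarrow Q$ away from the preimage of this open subset. A component of a general fiber has $p_g>0$. It maps onto the normalized closure of an orbit, and this map is smooth over the orbit. As the orbit is $\mathbb A^1$ or $\Gm$, this contradicts Lemma \ref{three}. The claim follows.

For $j\gg0$, the forms of degree $j$ vanishing on $Z$ and on $\Delta$ define two coherent subsheaves of $\Sym^j\mathcal G$. Over a dense Zariski open set $Y^\circ$ they are subbundles whose fibers cut out $Z_y$ and $\Delta_y$. Let $M$ be the product of $\PP^N$ with the two corresponding Grassmannians. For $y\in Y^\circ$ and $z\in Z_y$, the triple $(z,Z_y,\Delta_y)$ determines a $\PGL_{N+1}$-orbit in $M$. The Zariski closure $M_0$ of the union of these orbits is irreducible, because $Z$ is.

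By Rosenlicht's theorem, finitely many invariant functions separate the orbits in a dense invariant open subset of $M_0$. Local frames of $\mathcal G$ give meromorphic maps to $M_0$ from the parts of $Z$ over affinoids of $Y$. The pull-backs of the invariant functions glue to meromorphic functions on $Z$. By the claim, only finitely many points of a general $Z_y$ determine a given orbit. So one of these functions is non-constant on $Z_y$.
\end{proof}

\section{Hodge divisors}

Until Proposition \ref{cbf}, all varieties are smooth and projective over $\CC$.

\begin{definition}
Let $\VV$ be a polarized complex variation of Hodge structure on the complement of an snc divisor in $Z$. Assume that its local monodromy is quasi-unipotent and that its highest Hodge bundle $L$ has rank $1$. Then $L$ has a canonical extension to a $\QQ$-line bundle on $Z$. A $\QQ$-divisor $\lambda$ numerically equivalent to such an extension is called a \emph{Hodge divisor}.
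\end{definition}

Let $V$ be a fiber of $\VV$, and let $\wp$ be the map from the universal cover to $\PP(V)$ given by the line $L$. We use the following facts from \cite{Schmid}, \cite[\S5]{CKS} and \cite[\S1]{Deligne}. They need no lattice once quasi-unipotence is assumed; one applies them to the real variation $\VV\oplus\overline\VV$.
\begin{itemize}
\item The canonical extension commutes with pull-back by morphisms whose image meets the domain of $\VV$.
\item The curvature form $\alpha$ of $L$ is semipositive with kernel $\ker d\wp$. It is bounded by a metric of Poincar\'e type, and $\alpha^j$ represents $\lambda^j$. The divisor $\lambda$ is nef.
\item The variation $\VV$ is a direct sum of variations with irreducible monodromy. It is constant if its monodromy is trivial.
\end{itemize}

For integral variations the next result is due to OpenAI \cite{OAI1}. The use of the nef reduction is from \cite{FX}, and Steps 3 and 4 follow \cite{OAI1,FX}. Step 2 takes the place of the lattice.

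\begin{proposition}\label{adj}
Let $\lambda$ be a Hodge divisor on $Z$. There are a modification $\mu:Z_1\to Z$, a fiber space $\psi:Z_1\to T$ and a nef $\QQ$-divisor $\lambda_T$ such that $\mu^*\lambda\equiv\psi^*\lambda_T$ and $K_T+c\lambda_T$ is big for $c\gg0$.
\end{proposition}

\begin{proof}
We may assume that $\VV$ is irreducible, of rank $r$. By analytic continuation, the image under $\wp$ of any non-empty connected open set $U$ spans $V$. Since $\wp(U)$ is connected, we obtain:
\begin{equation}\label{scalar}
\text{an element of $\mathrm{GL}(V)$ fixing each point of $\wp(U)$ is a scalar.}
\end{equation}

\emph{Step 1. Descent.} Let $\psi$ be a model of the nef reduction of $\lambda$ \cite{BCE}. So $\lambda$ is numerically trivial on the general fibers, and it is positive on every non-contracted curve through a very general point. Over a dense open set $T^\circ$, the domain of $\VV$ is a topological fiber bundle with connected fibers. Along these fibers $\alpha$ vanishes, so $\wp$ is constant. By \eqref{scalar} their monodromy is scalar.

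Thus $\wp$ and the projective monodromy $\rho$ descend to $T^\circ$. The variation $\Sym^r\VV\otimes(\det\VV)^{-1}$ has trivial monodromy on the fibers, so it is constant on them and descends too. Its local monodromy on $T^\circ$ is quasi-unipotent, because a power of each boundary loop lifts to a boundary loop of a curve in $Z_1$. We may assume that $\Delta=T\setminus T^\circ$ is snc. Let $r\lambda_T$ be the Hodge divisor of the descended variation. Then $\psi^*\lambda_T\equiv\mu^*\lambda$. We may assume that $\ell=\dim T>0$.

\emph{Step 2. Monodromy.} Every curve through a very general point of $T$ has positive $\lambda_T$-degree. So $\rho$ has infinite image on the fundamental group of its normalized open part. In the terminology of \cite{CDY}, $\rho$ is \emph{big}.

The variation $\VV$ stays irreducible on every connected finite \'etale cover. Indeed, $L$ lies in one irreducible summand, and this summand contains the span of the image of $\wp$. Hence the identity component of the Zariski closure of $\rho$ in $\PGL(V)$ acts irreducibly, and so it is semisimple.

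By \cite[Theorem A]{CDY}, a quasi-projective manifold with a big Zariski dense representation in a semisimple group is of log general type. Let $\Delta_1$ be the union of the components of $\Delta$ around which $\rho$ is non-trivial. Then $\rho$ is defined on $T\setminus\Delta_1$. Applying the theorem to a finite \'etale cover of $T\setminus\Delta_1$, we find that $K_T+\Delta_1$ is big.

\emph{Step 3. The boundary.} We now write $\alpha$ for the curvature form of $\lambda_T$. Let $\nu\geq1$ be its generic rank, and let $H$ be an ample $\QQ$-divisor with K\"ahler form $\beta$. Then $\lambda_T^\nu H^{\ell-\nu}>0$. If $\nu=\ell$ we are done, so assume that $\nu<\ell$. We claim that
\begin{equation}\label{bdry}
\lambda_T^\nu\cdot H^{\ell-\nu-1}\cdot P=0\quad\text{for every component $P$ of $\Delta_1$.}
\end{equation}

The kernel of $d\wp$ is the kernel of a component of the Higgs field. So it extends to a foliation of codimension $\nu$ on $T$, regular at a general point of $P$. If it were transverse to $P$ there, the loops around $P$ could be taken inside the leaves. By \eqref{scalar}, $\rho$ would then be trivial on them. So $P$ is invariant. Near a general point it therefore has an equation $z_1$ with $dz_1\wedge\alpha^\nu=0$.

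Put $\Theta=\alpha^\nu\wedge\beta^{\ell-\nu-1}$. Choose a smooth metric on $\OO(P)$ with curvature $\gamma$, and let $u$ be the logarithm of the squared norm of the canonical section. Let $\chi$ be a smooth convex function with $\chi=0$ on $(-\infty,-1]$ and $\chi'=1$ on $[0,\infty)$. For every $N$, the number in \eqref{bdry} equals
$$\int\Theta\wedge\big((1-\chi'(u+N))\,\gamma+\chi''(u+N)\,du\wedge d^cu\big).$$
Let $N\to\infty$. The first term tends to $0$ by dominated convergence. In a chart with $P=\{z_1=0\}$ we have
$$du\wedge d^cu\leq C\big(\beta+i\,dz_1\wedge d\bar z_1/|z_1|^2\big),$$
and the contribution of $\beta$ also tends to $0$.

The remaining term vanishes in charts where $dz_1\wedge\alpha^\nu=0$. Such charts cover $P$ outside a proper closed subset. In any chart, the integral of this term over $\{(z_2,\dots,z_\ell)\in W\}$ is at most a constant times the Poincar\'e volume of $W$, uniformly in $N$. The closed subset has neighborhoods of arbitrarily small Poincar\'e volume, and \eqref{bdry} follows.

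\emph{Step 4. Removing the boundary.} Choose $H$ such that $K_T+\Delta_1-H$ is $\QQ$-effective. Subtract the components of $n\Delta_1$ from $n(H+c\lambda_T)$ one at a time and count sections. For a sufficiently ample $H'$, independent of $c$, this gives
$$\mathrm{vol}(H+c\lambda_T-\Delta_1)\geq(H+c\lambda_T)^\ell-\ell\,(H'+c\lambda_T)^{\ell-1}\cdot\Delta_1.$$
The first term is at least a positive multiple of $c^\nu$. The second is $O(c^{\nu-1})$, by \eqref{bdry} and the nefness of $\lambda_T$. So $H+c\lambda_T-\Delta_1$ is big for $c\gg0$, and hence so is $K_T+c\lambda_T$.
\end{proof}

In the next proof we use three results on a projective klt pair $(Z,B)$ with a fiber space $h:Z\to Y$.
\begin{itemize}
\item If $K_Z+B$ is big on the general fiber, then $\kappa(K_Z+B)\geq\dim Z-\dim Y+\kappa(Y)$ \cite[\S9]{KP}.
\item The sheaves $h_*\OO(n(K_{Z/Y}+B))$ are weakly positive \cite[Theorem 4.13]{Campana}.
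\item The set of $N\in\mathrm{Pic}^0(Z)$ with $H^0(n(K_Z+B)+N)\neq0$ is a finite union of torsion translates of abelian subvarieties \cite{Wang}.
\end{itemize}
Here $nB$ is integral. The reduction to \cite{KP} is that of \cite{OAI1,FX}, with an extra step for a numerically trivial twist.

\begin{theorem}\label{hodgesub}
Let $h:Z\to Y$ be a fiber space with $\kappa(Y)\geq0$, let $(Z,B)$ be klt, and let $\lambda$ be a Hodge divisor. Assume that $M=K_Z+B+\lambda$ is big on the general fiber. If $\kappa(M)\geq0$, or $H^0(\Omega^1_Z)=0$, or $Y$ is of general type, then
$$\kappa(M)\geq\dim Z-\dim Y+\kappa(Y).$$
\end{theorem}

\begin{proof}
Apply Proposition \ref{adj}. Blowing up further, we may assume that every divisor whose image in $T$ has codimension at least $2$ is $\mu$-exceptional. Choose a klt boundary $B_1$ such that $K_{Z_1}+B_1-\mu^*(K_Z+B)$ is effective and exceptional. Write
$$\mu^*\lambda=\psi^*\lambda_T+N,\qquad M_x=K_{Z_1}+B_1+x\psi^*\lambda_T.$$
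Then $N\equiv0$, and $\kappa(M)=\kappa(M_1+N+E)$ for every effective $\mu$-exceptional divisor $E$.

Fix a rational $c>1$ and an ample $\QQ$-divisor $H$ on $T$ with $K_T+c\lambda_T-H$ big. Fix a rational $0<\epsilon<1$ with $M_{1-\epsilon}$ big over $Y$. Define positive numbers $u,v,\delta$ by $u+v=\frac12$, $\epsilon u=(c-1)v$ and $\delta=v/(1-v)$. Then
\begin{equation}\label{convex}
M_1+N=\tfrac12(M_1+\delta\psi^*H+2N)+u(M_{1-\epsilon}+\delta\psi^*H)+v(M_c-\psi^*H).
\end{equation}

For rational $x\geq0$ the divisor $x\lambda_T+\delta H$ is ample. So $M_x+\delta\psi^*H$ is $\QQ$-linearly equivalent to the log canonical divisor of a klt pair. By \cite{KP}, for $x=1-\epsilon$ and $x=1$ its Iitaka dimension is at least $\dim Z-\dim Y+\kappa(Y)$. In particular $K_{Z_1}+B_1$ is $\QQ$-effective on the general fiber of $\psi$. By weak positivity,
$$M_c-\psi^*H=K_{Z_1/T}+B_1+\psi^*(K_T+c\lambda_T-H)$$
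becomes $\QQ$-effective after adding an effective $\mu$-exceptional divisor.

If $Y$ is of general type, \eqref{convex} now shows that $M$ is big, since bigness is a numerical property. In the other cases it suffices to see that $M_1+\delta\psi^*H+2N$ is $\QQ$-effective. If $H^0(\Omega^1_Z)=0$, this holds because $N$ is torsion. If $\kappa(M)\geq0$, then $n(M_1+\delta\psi^*H)+nN$ has a section for $n$ sufficiently divisible. By \cite{Wang}, $nN$ lies in a translate $\tau+A'$ of an abelian subvariety, with $\tau$ torsion, all of whose points have this property. The point $2nN-\tau$ lies in the same translate, which gives the required effectivity.
\end{proof}

We now return to rigid varieties. A $\QQ$-divisor on a smooth projective variety over $k$ is called a Hodge divisor if it becomes one under every complex embedding of every sufficiently large finitely generated field of definition. Theorem \ref{hodgesub} then holds over $k$. The boundary in the next statement is defined as in Fujino and Mori \cite{FM}.

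\begin{proposition}\label{cbf}
Let $X_0\to Z_0$ be a fiber space of rigid manifolds, with $Z_0$ projective, whose very general fiber $G$ has $\kappa(G)=0$. There are a bimeromorphic model $g:X\to Z$ with $Z$ projective, a klt pair $(Z,B)$ and a Hodge divisor $\lambda$ with the following property. For $n$ sufficiently divisible and every divisor $H$ on $Z$,
$$H^0(X,nK_X+g^*H)\subset H^0(Z,n(K_Z+B+\lambda)+H),$$
and equality holds if $H=0$. The inclusion preserves ratios of sections.
\end{proposition}

\begin{proof}
\emph{Step 1. The divisors.} Choose $m$ with $P_m(G)=1$. By GAGA, the direct image of $\omega^m_{X_0/Z_0}$ has a non-zero rational section $s$. Let $X'$ be its root cover and $d=\dim G$. Choose a dense open set $Z^\circ$ over which $X_0$ and $X'$ are smooth, $s$ is holomorphic and non-zero on each fiber, and the Hodge sheaves of $X'$ are locally free.

Modify $Z_0$ and $X_0$ outside $Z^\circ$, so that $\Delta=Z\setminus Z^\circ$ and its preimage are snc, and so that every prime divisor of $X_0$ dominates either $Z$ or a divisor of $Z$. For a component $P$ of $\Delta$ put
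$$b_P=1+\min_E\frac{o_E-1}{e_E}-t_P.$$
Then $0\leq b_P<1$. Let $B=\sum b_PP$ and $\lambda=\sum t_PP$.

The direct images of the pluricanonical sheaves have rank $1$. So each section of $lmK_X+g^*H$ is $s^l\eta$, with $\eta$ a rational pluricanonical form on $Z$. By \eqref{order}, $s^l\eta$ is regular as a section of $lmK_X+g^*H$ along all divisors dominating a divisor of $Z$ exactly when $\eta$ is a section of $lm(K_Z+B+\lambda)+H$. If $H=0$, such a form is holomorphic on $X_0$, hence on $X$. It remains to prove that $\lambda$ is a Hodge divisor.

\emph{Step 2. An algebraic Higgs sheaf.} Let $\mathcal V$ be the $\mu_m$-eigensheaf containing $\sigma$ in the $d$-th relative de Rham cohomology of $X'$ over $Z^\circ$. Its highest Hodge bundle has rank $1$. Indeed, if $\tau$ is a holomorphic $d$-form with the same character on a very general fiber, then $\tau/\sigma$ is a meromorphic function on $G$. Its poles lie on the zeros of $s$, so it is constant because $\kappa(G)=0$.

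The relative K\"ahler differentials of $X'$ over $Z$ extend $\mathcal V$ and its filtration to coherent sheaves on $Z$. The Koszul filtration of $\Omega^\bullet_{X'}$ extends $\nabla$ to a differential operator between coherent sheaves. So these objects are algebraic by GAGA. Apply semistable reduction and Lemma \ref{free} to a general curve in $Z$. This shows that $\nabla$ is regular with rational exponents.

Kawamata's covering trick gives, after enlarging $\Delta$, a smooth Galois cover $\pi:Z'\to Z$ branched along $\Delta$ such that $\pi^*\mathcal V$ has a logarithmic extension with nilpotent residues. The rational Chern classes of this extension vanish. Extend the Hodge filtration by saturated subsheaves. Let $(\EE=\bigoplus_{i\leq d}\EE^i,\theta)$ be the associated graded logarithmic Higgs sheaf. It is torsion free with vanishing rational Chern classes. By Lemma \ref{ordlem}, the divisor of the rational section $\sigma$ of $\EE^d$ is $\pi^*\lambda$.

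Fix a Galois invariant polarization of $Z'$. Restrict $\EE$ to a general complete intersection curve and pass to a finite cover over which $X'$ has semistable reduction. There $\EE$ becomes a direct summand of the Higgs bundle of Proposition \ref{ss}. Hence $(\EE,\theta)$ is slope semistable.

\emph{Step 3. A complex variation.} Descend the algebraic objects above to a finitely generated field and embed that field in $\CC$. Semistability is preserved.

Among the saturated graded Higgs subsheaves of degree $0$, let $\EE'$ be the smallest one containing $\EE^d$. Let $\EE''\subset\EE'$ be the largest one with no part in degree $d$. The quotient $\EE'/\EE''$ is Galois equivariant and has highest piece $\EE^d$. By construction it is stable with respect to graded subsheaves. It is therefore stable, since every Higgs subsheaf has an associated graded subsheaf of the same rank and degree.

By the Bogomolov inequality \cite[Theorem 6.5]{Mochizuki} and the Hodge index theorem, $\mathrm{ch}_2$ of the reflexive hull of each Jordan--H\"older factor of $\EE$ has degree at most $0$. These degrees have non-negative sum, because $\mathrm{ch}_2(\EE)=0$. So they all vanish. The reflexive hull $\EE_1$ of $\EE'/\EE''$ is then locally free \cite[\S2]{Langer}.

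By \cite[Theorem 9.4]{Mochizuki}, a stable logarithmic Higgs bundle for which $c_1$ and $\mathrm{ch}_2$ have degree $0$ has a pluriharmonic metric adapted to the trivial parabolic structure, unique up to a scalar. Uniqueness implies that this metric on $\EE_1$ is Galois invariant and that the grading is orthogonal. So $\EE_1$ defines a polarized complex variation of Hodge structure, which descends to $Z\setminus\Delta$. By \cite{Simpson}, its local monodromy on $Z'$ is unipotent and the canonical extension of its highest Hodge bundle is $\EE^d\cong\OO(\pi^*\lambda)$. Thus $\lambda$ is a Hodge divisor.
\end{proof}

\section{Abeloid varieties}

Let $A$ be an abeloid variety. As for abelian varieties, $A$ is commutative, morphisms of abeloid varieties preserving the origin are homomorphisms, and $[n]$ is finite \'etale. Quotients by abeloid subvarieties exist; they can be constructed from the duality of \cite[\S7.6]{Lut}. The K\"unneth formula shows that the \'etale fundamental group of $A$ is abelian and that $[n]$ acts on it by $n$. Hence a connected \'etale cover of degree $n$ is an isogeny, and it splits after pull-back by $[n]$.

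\begin{lemma}\label{gauss}
An irreducible closed subspace $V\subset A$ is either a translate of an abeloid subvariety, or has a resolution with $p_g\geq2$.
\end{lemma}

\begin{proof}
The invariant forms of degree $\dim V$ define the Gauss map of $V$. If $p_g\leq1$, the tangent space of $V$ is therefore a constant subspace $\mathfrak h$ of the Lie algebra. Near a smooth point, $V$ is then a coset of the exponential of a small ball in $\mathfrak h$. By irreducibility this small group preserves $V$. So the stabilizer of $V$, which is a closed subgroup, has dimension $\dim V$.
\end{proof}

We call $A$ \emph{bare} if $\dim A\geq2$ and every closed subspace other than $A$ is finite.

\begin{lemma}\label{simple}
A simple abeloid variety is either an abelian variety or bare.
\end{lemma}

\begin{proof}
Let $V\subset A$ be irreducible and closed, of minimal positive dimension. If $V\neq A$, then it has a non-constant meromorphic function by Lemma \ref{gauss}, and minimality forces $\dim V=1$. So if $A$ is not bare, it receives a non-constant map from a smooth proper curve $C$. Such a curve is projective. The sum map $\Sym^nC\to A$ is constant on linear systems, so it induces a surjective homomorphism from the Jacobian of $C$. Its kernel is algebraic by GAGA, and $A$ is an abelian variety.
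\end{proof}

\begin{lemma}\label{prod}
Let $A$ be bare and $T$ projective. An irreducible closed subspace $V\subset A\times T$ that dominates $A$ is a product $A\times T'$.
\end{lemma}

\begin{proof}
Let $T'$ be the image of $V$ in $T$. The general fiber of $V\to T'$ is $A$ or finite. In the second case, the preimage of a general curve in $T'$ would map onto a curve in $A$.
\end{proof}

\begin{proposition}\label{bare}
Let $a:X\to A$ be a fiber space with $A$ bare and $\kappa(X)=0$. Then $\kappa(F)=0$.
\end{proposition}

\begin{proof}
We are free to modify $X$ and to pull it back by $[n]$. Let $0\neq s\in H^0(\omega_X^m)$. On each model, $D$ denotes the zero divisor of $s$.

\emph{Step 1. Every prime divisor $E$ that does not dominate $A$ lies in $D$.} The image of $E$ is a point. After modifying $X$, there is a factorization $X\to A'\to A$ through a modification of $A$, such that $E$ dominates an exceptional divisor $P\subset A'$ with snc preimage. Let $\eta$ be an invariant volume form on $A$. Let $X'$ be the root cover of the relative form $s/\eta^m=\sigma^m$.

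The map $X'\to A$ is smooth outside a finite set. Let $\mathcal V$ be the double dual of its relative de Rham cohomology in degree $d=\dim F$. By Hartogs' theorem, the Gauss--Manin connection and the class of $\sigma$ extend to $\mathcal V$. In particular $\mathcal V$ is locally free.

Take a disc in $A'$ as in Lemma \ref{ordlem}. The pull-back of $\mathcal V$ and the bundle $\HH^d$ are lattices with nilpotent residue in the same meromorphic connection, so they coincide. Hence $t_P\geq0$ and $o_E\geq0$. Since $\ord_P\eta\geq1$, formula \eqref{order} gives $\ord_Es\geq m$.

\emph{Step 2. A map to a product.} After a modification, choose a surjection $h:X\to T$ onto a projective variety of the largest possible dimension. By Lemma \ref{prod}, the map $X\to A\times T$ is surjective. Apply Proposition \ref{fun} to a resolution of its Stein factorization. By the maximality of $\dim T$, the components of its very general fibers have Kodaira dimension $0$.

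For general $t\in T$, the Stein factorization of $h^{-1}(t)\to A$ is \'etale by purity, since $A$ has no divisors. These covers have bounded degree, so one map $[n]$ splits all of them. Pull $X$ back by $[n]$ and replace $T$ by a resolution of the Stein factorization of $h$. After a modification, $X\to A\times T$ is then a fiber space whose very general fiber has $\kappa=0$.

Call this model $X_0$. Modifying $T$ and $X$ once more, we may assume that every divisor of $X$ whose image in $T$ has codimension at least $2$ is exceptional over $X_0$.

\emph{Step 3. Extension of forms.} Let $E\subset X$ be a prime divisor dominating $A$. Its image in $A\times T$ is $A\times h(E)$ by Lemma \ref{prod}. So, for a general fiber $F$, each component of $E\cap F$ dominates $h(E)$, and it lies in $D$ only if $E$ does.

Let $\mathcal P$ be the finite set of prime divisors of $T$ that are images of components of $D$. Choose $F$ very general. We require that it avoid the components of $D$ that do not dominate $A$. We also require that the preceding remark hold for the other components of $D$, and for the finitely many divisors that dominate both $A$ and a member of $\mathcal P$.

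Suppose that $\kappa(F)>0$. Then $F$ has a non-constant meromorphic function with poles only on $D\cap F$. It is constant on the very general fibers of $F\to T$, since these have $\kappa=0$. So it comes from a rational function $\varphi$ on $T$.

Let $P$ be a pole of $\varphi$. Every divisor of $F$ dominating $P$ lies in $D$. By the choice of $F$, it follows first that $P\in\mathcal P$, and then that every divisor of $X$ dominating both $P$ and $A$ lies in $D$. By Step 1, every divisor of $X$ dominating $P$ lies in $D$. Hence $s^l\,h^*\varphi$ is holomorphic on $X_0$ for $l\gg0$. This contradicts $\kappa(X)=0$.
\end{proof}

We end this section with the two examples. Fix $q\in k$ with $0<|q|<1$, and let $C=\Gm/q^{\mathbb Z}$ be the Tate curve.

\begin{example}\label{ex1}
We construct a fiber space $X\to C$ with $\kappa(F)=0$ and $\kappa(X)=-\infty$.
\end{example}

Let $k$ be the fraction field of $W=W(\overline{\mathbb F}_p)$. Let $R$ be the ring of integers of a real quadratic field in which $p$ is inert, and let $\varepsilon\in R$ be a unit of infinite order. Fix an embedding $R\subset W$. Let $\Gamma$ be the Lubin--Tate group of $R\otimes\mathbb Z_p$ over $W$. Its reduction $\Gamma_0$ is the $p$-divisible group of a supersingular elliptic curve $E_0$.

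The ring $R$ acts on the abelian surface $E_0\otimes_{\mathbb Z}R$, and it acts diagonally on $\Gamma_0^2$. By Skolem--Noether, there is an $R$-linear isogeny $(E_0\otimes R)[p^\infty]\to\Gamma_0^2$. Dividing by its kernel gives an abelian surface with an action of $R$ and with $p$-divisible group $\Gamma_0^2$. By the Serre--Tate theorem, $\Gamma^2$ determines a formal lift with an action of $R$.

The generic fiber $F$ of this lift is an abeloid surface. The unit $\varepsilon$ acts on its Lie algebra as a scalar, hence on $H^0(\omega_F)$ by $\varepsilon^2$. Let $X$ be the quotient of $F\times\Gm$ by $(x,z)\mapsto(\varepsilon x,qz)$. An $m$-canonical form on $X$ is a Laurent series $\varphi$ with $\varepsilon^{2m}\varphi(qz)=\varphi(z)$. As $\varepsilon^{2m}q^j\neq1$ for all $j$, we get $\varphi=0$.

\begin{example}\label{ex2}
We construct a threefold with trivial canonical bundle for which part 3) of Conjecture K fails.
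\end{example}

Divide $\Gm^3$ by the group generated by the maps that send $(x,y,z)$ to
$$(qx,y,z),\qquad(zx,qy,z),\qquad(x,y,qz).$$
The quotient, an analogue of the Iwasawa manifold, is a smooth family of abeloid surfaces $A_z=\Gm^2/\langle(q,1),(z,q)\rangle$ over $C$. Divide by $(x,y,z)\mapsto(x^{-1},y^{-1},z)$ and blow up the singular locus. This gives a smooth family $X\to C$ of Kummer surfaces. The form $d\log x\wedge d\log y\wedge d\log z$ trivializes $\omega_X$. The fibers have no holomorphic $1$-forms, so $X\to C$ is the Albanese map.

Each $A_z$ is an extension of $C$ by $C$. By Poincar\'e reducibility, it is an abelian variety if and only if some character $x^iy^j$ with $i\neq0$ induces a map $A_z\to C$. This happens exactly when $z$ is a torsion point of $C$. Otherwise $A_z$ is not bimeromorphic to a projective surface, for it would then be a quotient of a Jacobian, as in Lemma \ref{simple}. So infinitely many fibers of $X\to C$ are projective, and infinitely many are not bimeromorphic to projective surfaces.

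\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{sub} a) and b)]
We may assume that $\kappa(F)\geq0$ and $\kappa(Y)\geq0$. A manifold of general type is bimeromorphic to a projective one, so we may also assume that $Y$ is projective. The base $Z$ of the relative Iitaka fibration $X\to Z\to Y$ is then projective, and $\dim Z-\dim Y=\kappa(F)$.

Apply Proposition \ref{cbf} to $X\to Z$, and put $M=K_Z+B+\lambda$. Then $\kappa(M)=\kappa(X)$. Taking for $H$ the pull-back of a sufficiently ample divisor on $Y$, we see that $M$ is big on the general fiber of $Z\to Y$. If $H^0(\Omega^1_X)=0$, then $H^0(\Omega^1_Z)=0$. So Theorem \ref{hodgesub} applies in each case.
\end{proof}

Theorem \ref{main} follows from the next statement and the universal property of the Albanese map.

\begin{theorem}\label{stein}
Let $X$ be a rigid manifold with $\kappa(X)=0$, and let $a:X\to A$ be a morphism to an abeloid variety, with Stein factorization $X\to Y\to A$. Then $Y$ is \'etale over a translate of an abeloid subvariety of $A$, and a very general fiber $F$ of $X\to Y$ has $\kappa(F)=0$.
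\end{theorem}

\begin{proof}
We have $\kappa(F)\geq0$, and we may assume that $a$ is not constant. We use induction on $\dim A$.

If $A$ is an abelian variety, then $Y$ is projective and its resolution has $\kappa\geq0$. Theorem \ref{sub} b) gives $\kappa(F)=\kappa(Y)=0$, and we conclude by \cite[Theorem 13]{Kaw81}. If $A$ is bare, then $a$ is surjective and $Y\to A$ is \'etale by purity. So $Y$ is a bare abeloid variety, and Proposition \ref{bare} applies.

By Lemma \ref{simple}, we may now assume that there is an abeloid subvariety $0\neq B\neq A$. Apply the induction hypothesis to $X\to A/B$. If this map is not surjective, then $a(X)$ lies in a translate of a smaller abeloid variety, and we are done. So its Stein factorization $Y_1$ is \'etale over $A/B$. A very general fiber $X_t$ of $X\to Y_1$ has $\kappa(X_t)=0$, and it maps into a coset of $B$. We may take $B$ simple. By induction, the image of $X_t$ is then a point or the whole coset.

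In the first case, $a(X)$ is the image of a generically finite meromorphic map from the abeloid variety $Y_1$. Its resolution has $p_g\leq1$. By Lemma \ref{gauss} it is a translate of an abeloid subvariety, of dimension less than $\dim A$. We conclude by induction.

In the second case $a$ is surjective. The induction hypothesis for $X_t$ and semicontinuity give $\kappa(F)=0$. It also shows that the Stein factorization of $X_t$ is \'etale over its coset. These covers have bounded degree, so one map $[n]$ splits all of them.

Let $\tilde X\to A$ be a component of the pull-back of $X$ by $[n]:A\to A$. Then $\kappa(\tilde X)=0$. By induction, the Stein factorization $\tilde Y_1$ of $\tilde X\to A/B$ is \'etale over $A/B$. By the choice of $n$, a very general fiber of $\tilde X\to\tilde Y_1$ maps onto a coset of $B$ with connected fibers. So the Stein factorization of $\tilde X\to A$ is $A\times_{A/B}\tilde Y_1$, which is \'etale over $A$. It is also a component of the pull-back of $Y$ by $[n]$, hence an \'etale cover of $Y$. Therefore $Y\to A$ is \'etale.
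\end{proof}

\begin{proof}[Proof of Theorem \ref{sub} c)]
Let $Y\to A$ be the Albanese map; note that $\kappa(Y)\geq0$. Let $\varphi:X\to W$ be a model of the Iitaka fibration of $X$, with very general fiber $G$. The map $f(G)\to A$ is generically finite onto its image. Theorem \ref{stein}, applied to $G\to A$, therefore shows two things. The components of a very general fiber of $G\to f(G)$ have $\kappa=0$. Also $f(G)$ is the image of a generically finite meromorphic map from an abeloid variety, so its resolution has $\kappa\leq0$.

We claim that the Iitaka fibration $Y\dashrightarrow Y_0$ contracts $f(G)$. Let $W'\subset W$ be a very general complete intersection of dimension $\dim Y-\dim f(G)$. The family of the subspaces $f(G)$ over $W'$ maps generically finitely onto $Y$. So pluricanonical forms on $Y$ pull back to a resolution of this family, and they restrict to pluricanonical forms on its fibers. Their ratios are constant on these fibers, which proves the claim.

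Hence $X\dashrightarrow Y_0$ factors through $W$, and $\varphi(F)$ lies in a general fiber of $W\dashrightarrow Y_0$. The components of a very general fiber of $F\to\varphi(F)$ are those of $G\to f(G)$, so they have $\kappa=0$. Easy addition now gives
$$\kappa(F)\leq\dim\varphi(F)\leq\dim W-\dim Y_0=\kappa(X)-\kappa(Y).\qedhere$$
\end{proof}

\end{document}
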